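\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={6.3in,8.5in},centering]{geometry}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\calf{\mathcal{F}}
\def\calj{\mathcal{J}}
\def\calz{\mathcal{Z}}
\def\cs{\mathbin{\#}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Nonorientable surfaces, smoothings, and the solvable filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a knot lies deep in the Cochran-Orr-Teichner filtration $\{\calf_h\}$, must it bound a small nonorientable surface in $B^4$? We show that it need not even be close to the next term of the filtration. For each $h\in\frac12\Z$ with $h>2$, and each large even $m$, there is a knot in $\calf_h$ of genus at most $m$ such that every connected locally flat cobordism from it to a knot in $\calf_{h+1/2}$, orientable or not, has $-\chi>m/4$. More than $m/2$ smoothings are needed to convert this knot into its mirror image. It also follows that each of these steps of the filtration survives in the topological rational homology cobordism group. The obstruction is a nilpotent Chern-Simons invariant of the two-fold branched cover, and it requires no ribbon hypothesis.
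\end{abstract}

\maketitle

\section{Introduction}

How many smoothings does it take to turn a knot into its mirror image, or into a slice knot? A smoothing is a band move, so a lower bound for the number needed to pass from $K$ to $J$ is
$$d(K,J)=\min\{-\chi(F)\},$$
where $F\subset S^3\times[0,1]$ ranges over connected locally flat cobordisms from $K$ to $J$, orientable or not. When $J$ is the unknot, this is the least first Betti number of a locally flat surface in $B^4$ bounded by $K$.

Livingston~\cite{Liv}, extending a result of Moore and Vazquez~\cite{MV}, obstructed chiral smoothings by applying Casson-Gordon invariants~\cite{CG} to ribbon M\"obius bands. The underlying inequality is due to Gilmer and Livingston~\cite{GL}, who used it to show that the nonorientable ribbon genus is unbounded. Batson~\cite{Bat} showed that the smooth nonorientable genus is unbounded; see also~\cite{OSS}. His bound fails for locally flat surfaces~\cite{FG}.

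The Casson-Gordon obstructions vanish on $\calf_{1.5}$, near the top of the solvable filtration of Cochran, Orr and Teichner~\cite{COT}. Cochran and Teichner~\cite{CT} showed that $\calf_n\ne\calf_{n.5}$ for all $n$, using $L^2$--signatures. Those obstructions are built on the infinite cyclic cover, and the complement of a nonorientable surface has no such cover. Here we construct obstructions of every order that do apply to nonorientable surfaces. Write $M(K)$ for the two-fold branched cover of $K$, and $jK$ for the connected sum of $j$ copies of $K$.

\begin{theorem}\label{thm:main}
Fix $h\in\frac12\Z$ with $h>2$, and an integer $N\ge1$. For every sufficiently large even $m$ there is a knot $K\in\calf_h$, of Seifert genus at most $m$, such that
$$d(jK,J)>jm/4\qquad\text{for all } J\in\calf_{h+1/2}\text{ and } 1\le j\le N.$$
More generally, every connected oriented topological cobordism $Z$ from $M(jK)$ to $M(J)$ with $\beta_1(Z)=0$ satisfies $\beta_2(Z)>jm/4$.
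\end{theorem}

Thus each quotient $\calf_h/\calf_{h+1/2}$, $h>2$, has infinite diameter with respect to $d$. Linear growth in the genus is the fastest possible, since a Seifert surface shows that $K$ is within distance $2m$ of the unknot.

\begin{corollary}\label{cor:main}
Let $h\in\frac12\Z$ with $h>2$.
\begin{itemize}
\item For every large even $m$, some $K\in\calf_h$ of genus at most $m$ has locally flat nonorientable four-genus greater than $m/4$, and is more than $m/2$ smoothings away from its mirror image.
\item Let $\mathcal G_h$ be the image of $\calf_h$ in the topological rational homology cobordism group under $K\mapsto M(K)$. Then $\mathcal G_h/\mathcal G_{h+1/2}$ is infinite.
\end{itemize}
\end{corollary}

The closest earlier result concerns orientable surfaces. Cha~\cite[Remark 5.6]{Cha} asked whether the topological four-genus is unbounded on each $\calf_h$, and Cha, Miller and Powell~\cite{CMP} proved this for $h=2$. Theorem~\ref{thm:main} includes a positive answer for all $h$. It also includes the statement that $\calf_{n.5}\ne\calf_{n+1}$ for $n\ge2$.

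The proof has three parts. In Section~\ref{sec:char} we replace the ribbon hypothesis by a careful choice of the extension of a character. In Sections~\ref{sec:knots} and~\ref{sec:cs} we construct knots with a prescribed tensor of twisted Massey products, and show that a small cobordism forces this tensor to be a short sum of products. In Section~\ref{sec:generic} we show that a generic tensor is not such a sum.

Several ideas are borrowed. The connections we use are Chen's formal power series connections~\cite{Chen}, and the invariant is that of Chern and Simons~\cite{ChS}. The surgeries are a form of Matveev's Borromean surgery~\cite{Mat}, whose effect on untwisted Massey products is described in~\cite{GaL}. Otto~\cite{Otto} used Milnor invariants to obstruct the solvability of links, and Park and Powell~\cite{PP} used triple linking numbers to obstruct knots from being homology ribbon.

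\section{Solvable knots and branched covers}

Four-manifolds will be topological, compact, connected and oriented, and surfaces will be locally flat. We use normal bundles and transversality as in~\cite[Chapter 9]{FQ}. The derived series of a group $G$ is denoted $G^{(i)}$, with $G^{(0)}=G$.

An {\it $h$--system} in a four-manifold $W$ is a finite set of pairs $(L_i,D_i)$ of closed connected oriented surfaces with trivial normal bundles, with the following properties.
\begin{itemize}
\item The surfaces are disjoint, except that $L_i$ meets $D_i$ transversely in one point.
\item The group $\pi_1(L_i)$ maps into $\pi_1(W)^{(\lceil h\rceil)}$, and $\pi_1(D_i)$ maps into $\pi_1(W)^{(\lfloor h\rfloor)}$.
\end{itemize}
A knot lies in $\calf_h$ if its zero surgery bounds a spin four-manifold $V$ such that the inclusion is an isomorphism on $H_1$, and $H_2(V)$ has a basis formed by an $h$--system. This is the usual geometric form of the definition; see~\cite{CMP,CHL}.

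From now on $h>2$ is fixed, and we set
$$n=\lfloor h\rfloor,\qquad k=2^{n-1}.$$

\begin{lemma}\label{lem:cover}
\begin{enumerate}
\item If $F\subset S^3\times[0,1]$ is a connected cobordism between knots, its two-fold branched cover $W(F)$ has $\beta_1=0$ and $\beta_2=-\chi(F)$.
\item If $J\in\calf_{h+1/2}$, then $M(J)$ bounds a four-manifold with $\beta_1=0$ that contains an $(h-\frac12)$--system of $\beta_2/2$ pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a finitely generated group has abelianization $\Z_2$. Then its index two subgroup has finite abelianization. Otherwise that subgroup would map onto $\Z_2$, so the group would map onto a finite $2$--group of order at least four, and the abelianization of such a group has order at least four.

For (1), apply this to the group of the complement of $F$ modulo the square of a meridian. We get $\beta_1(W(F))=0$, and so $\beta_3(W(F))=1$. Now use $\chi(W(F))=-\chi(F)$.

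For (2), let $V$ be as in the definition, with $t$ pairs, so that $\chi(V)=2t$. Attach a two-handle to the double cover of $V$ along the preimage of a meridian $\mu$, so that the boundary becomes $M(J)$. The observation above, applied to $\pi_1(V)/\langle\langle\mu^2\rangle\rangle$, gives $\beta_1=\beta_3=0$. The Euler characteristic is $4t+1$, so $\beta_2=4t$. Each pair of surfaces lifts to two pairs. These form an $(h-\frac12)$--system because the index two subgroup contains $\pi_1(V)^{(1)}$.
\end{proof}

If $W$ contains a system, let $W^\circ$ be the complement of open tubular neighborhoods of the $L_i$. Its new boundary components are the products $L_i\times S^1$.

\begin{lemma}\label{lem:depth}
Suppose that the system is an $(h-\frac12)$--system, and let $\Pi=\pi_1(W^\circ)$. Then $\pi_1(L_i\times S^1)$ maps into $\Pi^{(n)}$. If $h=n+\frac12$, the meridian of $L_i$ lies in $\Pi^{(n+1)}$.
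\end{lemma}

\begin{proof}
Let $a=\lfloor h-\frac12\rfloor$. The kernel $R$ of $\Pi\to\pi_1(W)$ is normally generated by the meridians. Each meridian bounds a punctured copy of $D_i$, whose loops lie in $R\,\Pi^{(a)}$. Hence, if $R\subset\Pi^{(l)}$ with $l\le a$, then $R\subset\Pi^{(l+1)}$. By induction, $R\subset\Pi^{(a+1)}\subset\Pi^{(n)}$. Since $\lceil h-\frac12\rceil=n$, all loops in $L_i\times S^1$ lie in $R\,\Pi^{(n)}=\Pi^{(n)}$. If $h=n+\frac12$, then $a=n$.
\end{proof}

\section{Extending characters}\label{sec:char}

A character is a homomorphism $\rho\co H_1(X)\to S^1$, and $H^*(X;\rho)$ denotes cohomology with the corresponding twisted complex coefficients. The ribbon hypothesis in~\cite{GL,Liv} controls the first twisted cohomology of a four-manifold relative to its boundary. Without that hypothesis this group can be large, but it always vanishes for a suitable extension of the character.

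\begin{theorem}\label{thm:extend}
Let $X$ be a compact connected manifold with connected boundary $Y$ and with $H_1(X)$ finite. If a character $\rho$ of $Y$ has order a power of a prime $p$ and extends over $X$, then it has an extension for which $H^1(X,Y;\rho)=0$.
\end{theorem}

\begin{proof}
Let $G=\pi_1(X)$, and let a free group $F$ with basis $x_1,\dots,x_l$ map onto $G$. Call the elements of the kernel of $\pi_1(Y)*F\to G$ relators. Their vectors of exponent sums in the $x_i$ form a subgroup of $\Z^l$ with finite quotient $H_1(X,Y)$. After a change of basis of $F$, there are relators $r_1,\dots,r_l$ whose exponent vectors $d_1e_1,\dots,d_le_l$ span this subgroup. Let $q_i$ be the largest power of $p$ dividing $d_i$. Then $G$ maps onto $B=\bigoplus\Z_{q_i}$, with $\pi_1(Y)$ mapping trivially and $x_i$ mapping to the generator $t_i$ of the $i$th summand.

Choose an extension $\rho_0$ of $p$--power order, with values in $\Z[\zeta]$, where $\zeta\ne1$ is a root of unity of $p$--power order. Map $G$ to the units of $\Z[\zeta][B]$ by $g\mapsto\rho_0(g)[g]$, and let $P$ be the image of the Fox matrix $(\partial r_i/\partial x_j)$.

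We claim that $\det P\ne0$. Reduce modulo $1-\zeta$, so that the entries lie in $R=\mathbb F_p[B]$. The letters from $\pi_1(Y)$ now map to $1$ and can be deleted, which turns $r_i$ into $x_i^{d_i}$ times an element of $F^{(1)}$. Consider the Koszul complex $\bigwedge R^l$, with $\partial e_i=t_i-1$. The Fox gradient of an element of $F^{(1)}$ is a combination of the vectors $(t_a-1)e_b-(t_b-1)e_a$, so it is a boundary. Thus the $i$th row of $P$ is homologous to the cycle $N_ie_i$, where
$$N_i=(d_i/q_i)(1+t_i+\dots+t_i^{q_i-1}).$$
Products of homologous cycles are homologous, and there are no nonzero boundaries in the top degree. Hence $\det P=N_1\cdots N_l\ne0$ in $R$. (This is the classical computation of the socle of a complete intersection; compare~\cite{Wie}.)

It follows that $\det P\neq0$ in $\C[B]$, so $\psi(\det P)\ne0$ for some character $\psi$ of $B$. Take the extension $\rho_0\psi$. An element of $H^1(X,Y;\rho_0\psi)$ is a crossed homomorphism on $G$ that vanishes on $\pi_1(Y)$. Its vector of values on the $x_i$ is annihilated by the invertible matrix $\psi(P)$, so it is zero.
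\end{proof}

\begin{corollary}\label{cor:betti}
Let $Y$ be a connected sum of $\nu$ lens spaces with fundamental group $\Z_3$. Suppose that $Y=\partial X$, where $\beta_1(X)=0$ and $X$ contains a $1$--system of $t$ pairs, and suppose that $g=\beta_2(X)-2t\le\nu/4$. Then $X$ has a character $\rho$, nontrivial on $Y$, such that:
\begin{enumerate}
\item the image $U$ of $H^1(X;\rho)$ in $H^1(Y;\rho)$ has dimension at least $\nu/16-1$;
\item $\dim H^2(X,Y;\rho^w)\le 2t+2\nu$ for $w=0,\pm1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\delta$ be the dimension over $\mathbb F_3$ of the image of $H_1(Y)$ in $H_1(X)$. By duality, the image of $H^2(X)\to H^2(Y)$ has dimension $\nu-\delta$. The torsion subgroup $\Hom(H_1(X),\Q/\Z)$ of $H^2(X)$ maps onto the space of extendable characters, which has dimension $\delta$. The cokernel of the intersection form of $X$ is generated by $g$ elements, since the system spans a unimodular summand. Therefore $\nu-\delta\le\delta+g$, and $\delta\ge3\nu/8$.

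A subspace of $\mathbb F_3^\nu$ of dimension $\delta$ contains a vector with at least $\delta$ nonzero entries. So some extendable character is nontrivial on exactly $\omega\ge3\nu/8$ of the summands of $Y$, and for it $\dim H^1(Y;\rho)=\omega-1$. Extend it as in Theorem~\ref{thm:extend}.

Now $H^1(X;\rho)\cong U$. By duality and complex conjugation, $H^3(X;\rho)=0$. The groups in degrees $0$ and $4$ also vanish. Since $\chi(X)=1+g+2t$, duality gives
$$\dim H^2(X,Y;\rho^{\pm1})=2t+1+g+\dim U.$$
As $\dim U\le\nu-1$, this proves (2), the case $w=0$ being immediate.

The character is trivial on each surface of the system. Evaluation on these surfaces is a map $H^2(X,Y;\rho)\to\C^{2t}$, which is onto because of their intersection pattern. It vanishes on the image of $H^1(Y;\rho)$, which has dimension $\omega-1-\dim U$. Hence
$$\omega-1-\dim U\le1+g+\dim U,$$
and (1) follows.
\end{proof}

\section{A family of solvable knots}\label{sec:knots}

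\subsection{Three commutators}
Let $w_0$ be a single letter, and let $w_{i+1}$ be the commutator of two copies of $w_i$ in disjoint sets of letters. Define words $a,b,c_1,c_2$, in disjoint sets of letters, as follows.
\begin{itemize}
\item The words $c_1$ and $c_2$ are copies of $w_{n-2}$.
\item If $h=n$, then $a$ and $b$ are copies of $[w_{n-2},x]$, where $x$ is a new letter.
\item If $h=n+\frac12$, then $a$ and $b$ are copies of $w_{n-1}$.
\end{itemize}
Put $c=[c_1,c_2]$. The numbers of letters in $a,b,c$ are $(\frac k2+1,\frac k2+1,k)$ if $h=n$, and $(k,k,k)$ if $h=n+\frac12$. Call the total $2e$, so that $e=k+1$ or $e=3k/2$. Each of the three numbers is at most $e$, and any two of them have sum greater than $e$. Since $k\ge4$ when $h=n$, we also have
\begin{equation}\label{eq:degrees}
e<2k,\qquad 2e<3k\ \text{ if } h=n,\qquad 2e<4k\ \text{ if } h=n+\tfrac12.
\end{equation}

Name the letters $x_1,\dots,x_{2e}$ in the order in which they occur in the bracket expressions $a,b,c$. Reading $[x,y]$ as $xy-yx$ turns $a,b,c$ into noncommutative polynomials, and we set
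$$f(x_1,\dots,x_{2e})=(ab-ba)c.$$
This polynomial is multilinear. The monomial $x_1\cdots x_{2e}$ has coefficient $1$. No other cyclic rotation of it occurs, since every monomial of $f$ ends with the letters of $c$.

\subsection{The knots}
Let $K_0$ be the connected sum of $m/2$ copies of $T(2,3)\cs -T(2,3)$. It is a fibered ribbon knot, with fiber $F_0$ of genus $m$. Let $\Gamma=\pi_1(S^3-F_0)$, a free group. Let $\Gamma_0$ be the kernel of $\Gamma\to H_1(\Gamma;\Z_3)$, and let $\Lambda$ be the image of $\Gamma^{(1)}$ in $H_1(\Gamma_0)$. This is a free abelian group of finite rank.

Take two disks in $S^3$ that meet in a single clasp and are bounded by a Hopf link. Add a small trivial handle to each, obtaining punctured tori $S$ and $S'$. A regular neighborhood $H$ of $S\cup S'$ is a handlebody. Its fundamental group, based on the clasp, is free on the standard generators of $\pi_1(S)$ and $\pi_1(S')$.

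Given $\lambda\in\Lambda^{\otimes2e}$, write it as a sum of tensors $\xi_1\otimes\dots\otimes\xi_{2e}$ with each $\xi_i\in\Gamma^{(1)}$. For each term, embed a copy of $H$ in $S^3-F_0$ so that the generators of $S$ represent $a(\xi),b(\xi)$ and those of $S'$ represent $c_1(\xi),c_2(\xi)$. We can arrange that in $S^3$ these embeddings are isotopic to a split union of standard ones. To do so, start with standard copies in a small ball and push their handles across the bands of $F_0$ by finger moves. These moves are isotopies in $S^3$, and they realize all homotopy classes because the meridians of the bands normally generate $\Gamma$.

Zero-framed surgery on all the Hopf links yields $S^3$ again. Denote the image of $K_0$ by $K_\lambda$; the choices made will not matter. The surface $F_0$ survives, so $K_\lambda$ has genus at most $m$.

Attach the two handles for a given Hopf link to the top of $H\times[0,1]$, and form the tori
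$$L=(S\times\tfrac23)\cup(\partial S\times[\tfrac23,1])\cup\text{core},\qquad
D=(S'\times\tfrac13)\cup(\partial S'\times[\tfrac13,1])\cup\text{core}.$$
They have trivial normal bundles and meet transversely in one point. The generators of $\pi_1(L)$ can be pushed down to $H\times0$ in the complement of $L$. The disk $(\partial S'\times[0,1])\cup\text{core}$ meets $L$ once. Hence, in the complement of $L$:
\begin{quote}
$(*)$ A basis of $\pi_1(L\times S^1)$ is represented by $a(\xi)$, $b(\xi)$, and a conjugate of $c(\xi)^{\pm1}$. The conjugating loop lies in the union of $H\times[0,1]$ and the two handles.
\end{quote}

\begin{lemma}\label{lem:solvable}
The knot $K_\lambda$ lies in $\calf_h$.
\end{lemma}

\begin{proof}
Attach all of the two-handles to the exterior of a ribbon disk for $K_0$. The result $V$ is bounded by the zero surgery on $K_\lambda$, and $H_1(V)\cong\Z$ is generated by a meridian. The tori $L$ and $D$ form a basis of $H_2(V)$; in particular, $V$ is spin. Since $\Gamma$ maps into $\pi_1(V)^{(1)}$, each $\xi_i$ lies in $\pi_1(V)^{(2)}$. Therefore $c_1(\xi),c_2(\xi)\in\pi_1(V)^{(n)}$ and $a(\xi),b(\xi)\in\pi_1(V)^{(\lceil h\rceil)}$.
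\end{proof}

\subsection{The associated tensors}
Fix $j\ge1$ and let $Y=M(jK_0)$. This is a connected sum of $\nu=jm$ lens spaces with fundamental group $\Z_3$. The two lifts of $S^3-F_0$ to $M(K_0)$ are the halves of a Heegaard splitting. We thus have homomorphisms
$$\iota_s\co\Gamma\to\pi_1(Y),\qquad s=1,\dots,2j,$$
two of which map onto each of the $j$ free factors $\pi_1(M(K_0))$.

Let $\rho$ be a nontrivial character of $Y$. A class $u\in H^1(Y;\rho)$ restricts to a well-defined homomorphism $\ker\rho\to\C$. Since $\iota_s(\Gamma_0)\subset\ker\rho$, the function $\xi\mapsto u(\iota_s\xi)$ extends to a linear function on $\Lambda_\C=\Lambda\otimes\C$.

Fix $r\ge1$, and let $V_i$, for $i\in\Z_{2e}$, be copies of $\C^r$. Define a graded algebra without unit,
$$T=\bigoplus_{i\in\Z_{2e}}\ \bigoplus_{l=1}^{2e}T_{i,l},\qquad T_{i,l}=V_{i+1}\otimes\dots\otimes V_{i+l}.$$
Elements of $T_{i,l}$ have degree $l$. The product $T_{i,l}\times T_{i',l'}\to T$ is concatenation if $i'=i+l$ and $l+l'\le2e$, and is zero otherwise. Let
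$$\tr\co T\to V_1\otimes\dots\otimes V_{2e}$$
be zero in degrees less than $2e$, and the cyclic reordering of factors in degree $2e$. Then $\tr(xy)=\tr(yx)$.

Given $u\in H^1(Y;\rho)^r$ and $v\in H^1(Y;\bar\rho)^r$, let $P_s\xi\in T$ be the element of degree one whose component in $V_i$ is $u(\iota_s\xi)$ for $i$ odd and $v(\iota_s\xi)$ for $i$ even. Define a linear map on $\Lambda_\C^{\otimes2e}$ by
$$\Phi_{u,v}(\xi_1\otimes\dots\otimes\xi_{2e})=\sum_{s=1}^{2j}\tr f(P_s\xi_1,\dots,P_s\xi_{2e}).$$
One may think of $\Phi_{u,v}(\lambda)$ as a table of twisted Massey products of $M(jK_\lambda)$, although we will not need this interpretation.

Finally, let $\calz\subset V_1\otimes\dots\otimes V_{2e}$ be the set of tensors of the form
$$\sum_I\sum_{q=1}^{2\nu}\kappa_{I,q}\otimes\psi_{I,q},\qquad \kappa_{I,q}\in\bigotimes_{i\in I}V_i,\quad\psi_{I,q}\in\bigotimes_{i\notin I}V_i,$$
where $I$ runs over the cyclic intervals in $\Z_{2e}$ with $2\le|I|\le e$. There are at most $2e^2$ such intervals, and each factor has at most $r^{2e-2}$ entries. So $\calz$ is a constructible set with
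\begin{equation}\label{eq:dim}
\dim\calz\le 8e^2\nu\, r^{2e-2}.
\end{equation}

\section{Chern-Simons invariants and small fillings}\label{sec:cs}

\begin{theorem}\label{thm:obstruction}
Suppose that $M(jK_\lambda)$ bounds a four-manifold $W$ with $\beta_1(W)=0$, that $W$ contains an $(h-\frac12)$--system of $t_0$ pairs, and that $\beta_2(W)-2t_0\le\nu/4$. Then there are a nontrivial character $\rho$ of $Y$ and a subspace $U\subset H^1(Y;\rho)$ of dimension at least $\nu/16-1$ such that
$$\Phi_{u,\bar u}(\lambda)\in\calz\qquad\text{for all }u\in U^r.$$
\end{theorem}

\begin{proof}
We build a nearly flat connection with coefficients in a quotient of $T$, and then apply Stokes' theorem.

\smallskip
\noindent{\bf Step I. The four-manifold.} Surgery on the $2j$ copies of each Hopf link converts $Y$ into $M(jK_\lambda)$. Let $X$ be the union of $W$ with the trace of these surgeries, so that $\partial X=Y$ and $\beta_1(X)=0$. The given pairs in $W$, together with the pairs of tori in the trace, form a $1$--system in $X$. If there are $t$ pairs in all, then $\beta_2(X)-2t=\beta_2(W)-2t_0$. Choose $\rho$ and $U$ by Corollary~\ref{cor:betti}.

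The boundary of $X^\circ$ consists of $Y$ and components $B=L\times S^1$, and $\rho$ is trivial on each $B$. For $w=0,\pm1$, let
$$E_w=\ker\Big(H^2(X^\circ,Y;\rho^w)\to\bigoplus_B H^2(B;\C)\Big).$$
By the Mayer-Vietoris sequence, each element of $E_w$ extends to a class in $H^2(X,Y;\rho^w)$ that vanishes on every $L$. Such classes form a subspace of codimension $t$. That subspace contains the Thom classes of the surfaces $L$, which are independent and restrict to zero on $X^\circ$. Both the codimension and the independence follow by pairing with the surfaces $D$. Hence
\begin{equation}\label{eq:E}
\dim E_w\le2\nu.
\end{equation}

\noindent{\bf Step II. Connections.} The complement of an interior point of $X^\circ$ has a smooth structure~\cite[Section 8.2]{FQ}. We use smooth forms on this complement which near the missing point are constant in degree zero and vanish in positive degrees. They form a fine resolution of the constant sheaf on $X^\circ$, and likewise with flat coefficients. So they compute cohomology, those with zero pullback to $Y$ compute cohomology relative to $Y$, and Stokes' theorem holds.

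Let $\pi_1(X^\circ)$ act on $V_i$ by $\rho$ for $i$ odd and by $\bar\rho$ for $i$ even. It then acts on each $T_{i,l}$ by some $\rho^w$ with $w\in\{0,\pm1\}$, and trivially in degree $2e$. This defines a flat bundle of algebras with fiber $T$. If $\calj$ is a two-sided ideal generated by elements of the summands $T_{i,l}$, the same is true of $\overline T=T/\calj$, and $\tr$ is defined on $\overline T$ modulo $\tr\calj$.

A connection is a one-form $A$ with values in this bundle, and its curvature is $\Omega=dA+A\wedge A$. From here on, degree refers to the grading of $T$, and a subscript denotes the part of that degree.

Fix $u\in U^r$. Extend $u$ and $\bar u$ over $X$ and represent the extensions by closed forms on $X^\circ$. Placing these in the odd and even $V_i$, respectively, gives a closed connection $A_1$ of degree one. The punctured lens spaces that make up $Y$ have no twisted first cohomology. So, after adding an exact form, we may assume that the pullback of $A_1$ to $Y$ is supported on disjoint necks $S^2\times[0,1]$, where it is pulled back from $[0,1]$. Then
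\begin{equation}\label{eq:Y}
dA_1=0\quad\text{and}\quad A_1\wedge A_1=0\quad\text{on }Y.
\end{equation}

Suppose that $A$ has degree one part $A_1$ and that $\Omega$ has degree at least $l$. Then $A$ is flat over $R=\overline T/\overline T_{\ge l}$, and has a holonomy homomorphism from $\ker\rho\subset\pi_1(X^\circ)$ to the nilpotent group $1+R$. Degrees add under commutators, so $\pi_1(X^\circ)^{(i)}$ maps into $1+R_{\ge2^{i-1}}$ for $i\ge1$. The holonomy of $\iota_s\xi$ is $1+P_s\xi$ plus terms of higher degree. Consequently the holonomy of $\iota_sa(\xi)$ is $1+a(P_s\xi)$ plus terms of higher degree, and similarly for $b$ and $c$.

\smallskip
\noindent{\bf Step III. A normal form on $B$.} Continue to suppose that $\Omega$ has degree at least $l$, where $2\le l\le e+1$. Choose generators of $\pi_1(B)$ consisting of a standard set for $L$ and the meridian, using the basis $(*)$ if $B$ lies in the trace. Let $\theta_\alpha$ be the dual closed one-forms, pulled back from the two factors of $B$. The logarithms of the holonomies of the generators have lifts $y_\alpha\in\overline T$ with the following properties.
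\begin{itemize}
\item If $B$ lies in $W$, then by Lemma~\ref{lem:depth} every $y_\alpha$ has degree at least $k$. If also $h=n+\frac12$, the one belonging to the meridian has degree at least $2k$.
\item If $B$ lies in the trace, the three $y_\alpha$ are $a(P_s\xi)$, $b(P_s\xi)$ and $\pm c(P_s\xi)$, each up to terms of higher degree. The conjugation in $(*)$ does not affect this, since the conjugating loop lies in $\ker\rho$.
\end{itemize}
In either case all commutators $[y_\alpha,y_{\alpha'}]$ have degree greater than $e$. Thus the connection
$$A^B=\sum_\alpha y_\alpha\theta_\alpha$$
has curvature $\Omega^B$ of degree greater than $e$. Over $R$ it is flat and has the same holonomy as $A|_B$, so over $R$ the two are gauge equivalent. Lift the gauge transformation to a map $B\to1+\overline T$. It carries $A|_B$ to a connection
\begin{equation}\label{eq:normal}
A^B+\tau,\qquad\text{with $\tau$ of degree at least $l$.}
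\end{equation}
It conjugates the curvature, and so does not change $\Omega_l$. Hence, if $l\le e$, then $\Omega_l|_B=d\tau_l$ is exact.

\smallskip
\noindent{\bf Step IV. Removing curvature.} Begin with $A=A_1$ and $\calj=0$, so that $\Omega$ has degree at least two. Assume inductively that $A=A_1$ on $Y$ and that $\Omega$ has degree at least $l$, where $2\le l\le e$.

The Bianchi identity $d\Omega=\Omega\wedge A-A\wedge\Omega$ shows that $\Omega_l$ is closed. It vanishes on $Y$ by~\eqref{eq:Y}, and it is exact on each $B$ by Step III. So for each $i$, its component in $\overline T_{i,l}$ has a class in $E_w\otimes\overline T_{i,l}$, for the appropriate $w$. Expand this class in a basis of $E_w$, lift the coefficients to $T_{i,l}$, and add them to the generators of $\calj$. By~\eqref{eq:E}, we have added at most $2\nu$ generators for each $i$.

Over the new quotient, $\Omega_l=d\sigma$, where $\sigma$ has degree $l$ and vanishes on $Y$. Replace $A$ by $A-\sigma$. Its curvature now has degree at least $l+1$.

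At the end of the induction, $\Omega$ has degree greater than $e$. The ideal $\calj$ is generated by at most $2\nu$ elements from each $T_{i,l}$ with $2\le l\le e$. By the cyclic symmetry of $\tr$, we have $\tr\calj\subset\calz$.

\smallskip
\noindent{\bf Step V. Stokes' theorem.} On a closed oriented three-manifold, let
$$\CS(A)=\int\tr\big(A\wedge dA+\tfrac23A\wedge A\wedge A\big).$$
On $X^\circ$ the derivative of the integrand is $\tr(\Omega\wedge\Omega)$, which is zero because it has degree greater than $2e$. The contribution of $Y$ is zero by~\eqref{eq:Y}. Therefore $\sum_B\CS(A|_B)=0$ modulo $\tr\calj$.

The value of $\CS$ is constant along a path of gauge transformations, and every map $B\to1+\overline T$ is joined to the identity by a straight line. So we can compute with~\eqref{eq:normal}, taking $l=e+1$. We have
$$\CS(A^B+\tau)-\CS(A^B)=\int_B\tr\big(2\tau\wedge\Omega^B+\tau\wedge d_{A^B}\tau+\tfrac23\tau\wedge\tau\wedge\tau\big)=0,$$
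since each term has degree greater than $2e$. As $A^B$ is closed,
$$\CS(A|_B)=\tfrac23\int_B\tr(A^B\wedge A^B\wedge A^B).$$

If $B$ lies in $W$, a nonzero product of three of the $\theta_\alpha$ must include the one dual to the meridian. The integrand therefore has degree at least $3k$, and at least $4k$ if $h=n+\frac12$. By~\eqref{eq:degrees}, it vanishes.

If $B$ lies in the trace, it is a three-torus, and the value is $\pm2\tr([y_1,y_2]y_3)$. The leading terms of the $y_\alpha$ already have total degree $2e$, so this equals
$$\pm2\tr f(P_s\xi_1,\dots,P_s\xi_{2e}).$$
The sign is the same for all such $B$, because they all arise from orientation-preserving embeddings of the one model $H$ in $Y$. Summing over $s$ and over the terms of $\lambda$, we find that $\Phi_{u,\bar u}(\lambda)\in\tr\calj\subset\calz$.
\end{proof}

\section{Choosing the tensor}\label{sec:generic}

The $2j$ summands in the definition of $\Phi_{u,v}$ might cancel. When $v=\bar u$, positivity limits the cancellation.

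\begin{lemma}\label{lem:rank}
There is a constant $C$, depending only on $e$ and $N$, with the following property. If $j\le N$ and $U\subset H^1(Y;\rho)$ is a subspace of dimension at least $Cr$, then $\rank\Phi_{u,\bar u}\ge\binom r{2e}$ for some $u\in U^r$.
\end{lemma}

\begin{proof}
For a single class $u\in U$ and for $\eta\in\Lambda_\R=\Lambda\otimes\R$, put
$$\langle u,\eta\rangle=(u(\iota_s\eta))_s\in\C^{2j}.$$
Suppose that $u$ pairs to zero with every $\eta$. Then it vanishes on the commutator subgroup of each factor $\pi_1(M(K_0))$. That subgroup has finite index, so $u$ restricts to zero in the cohomology of the factor. By the Mayer-Vietoris sequence, such classes form a space of dimension less than $j$.

We choose pairs $(u_1,\eta_1),(u_2,\eta_2),\dots$ so that $\langle u_p,\eta_q\rangle=0$ for $p\ne q$, and $z_p=\langle u_p,\eta_p\rangle$ is a unit vector. Suppose that $t$ pairs have been chosen. The annihilator $U'$ of the $\eta_p$ has codimension at most $2jt$ in $U$. The annihilator $\Lambda'$ of the $u_p$ has real codimension at most $4jt$ in $\Lambda_\R$. If $U'$ annihilates $\Lambda'$, then $U'$ maps to $\Hom_\R(\Lambda_\R/\Lambda',\C^{2j})$ with kernel of dimension less than $j$, and so $\dim U'<j+8j^2t$. Thus a further pair can be chosen whenever $\dim U\ge j+10j^2t$.

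For unit vectors $\zeta_1,\dots,\zeta_{2e}\in\C^{2j}$, set
$$\varphi(\zeta_1,\dots,\zeta_{2e})=\sum_s\zeta_{1,s}\,\bar\zeta_{2,s}\cdots\zeta_{2e-1,s}\,\bar\zeta_{2e,s}.$$
This is positive when all the vectors are equal. By compactness, the unit sphere has a finite cover, depending only on $e$ and $j$, such that $\varphi\ne0$ whenever all its arguments lie in one set of the cover. If $C$ is large enough, the pigeonhole principle gives $r$ of our pairs whose vectors $z_p$ lie in one such set. Number these $1,\dots,r$ and let $u=(u_1,\dots,u_r)$.

Let $p_1<\dots<p_{2e}$ and $q_1<\dots<q_{2e}$, and consider the $(q_1,\dots,q_{2e})$ entry of
$$\Phi_{u,\bar u}(\eta_{p_1}\otimes\dots\otimes\eta_{p_{2e}}).$$
It is zero unless the two sequences agree. If they agree, the only terms that contribute are those that place $\eta_{p_i}$ in $V_i$ for every $i$. These come from the cyclic rotations of $x_1\cdots x_{2e}$ in $f$, so the entry is $\varphi(z_{p_1},\dots,z_{p_{2e}})\ne0$. We have found a nonsingular diagonal submatrix of size $\binom r{2e}$.
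\end{proof}

Set $r=\lfloor m/(32C)\rfloor$. For large $m$ we have $Cr\le m/16-1$.

\begin{lemma}\label{lem:generic}
If $m$ is sufficiently large, there is a $\lambda\in\Lambda^{\otimes2e}$ with the following property. For every $j\le N$, every nontrivial character $\rho$ of $M(jK_0)$, and all $u,v$ with $\rank\Phi_{u,v}\ge\binom r{2e}$, we have $\Phi_{u,v}(\lambda)\notin\calz$.
\end{lemma}

\begin{proof}
Fix $j$ and $\rho$. Consider the set of triples $(u,v,\lambda)$, with $\lambda\in\Lambda_\C^{\otimes2e}$, for which the rank condition holds and $\Phi_{u,v}(\lambda)\in\calz$. This set is constructible. The pair $(u,v)$ lies in a space of dimension at most $2\nu r$. Once $u$, $v$ and the value in $\calz$ are specified, $\lambda$ is confined to an affine subspace of codimension at least $\binom r{2e}$. By~\eqref{eq:dim}, the set of triples has dimension at most
$$\dim\Lambda_\C^{\otimes2e}-\binom r{2e}+2\nu r+8e^2\nu\,r^{2e-2}.$$
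The binomial coefficient grows like a positive multiple of $m^{2e}$, while the last two terms are $O(m^{2e-1})$. So for large $m$, independently of $j$ and $\rho$, the tensors $\lambda$ that occur lie in a proper algebraic subset of $\Lambda_\C^{\otimes2e}$. There are finitely many pairs $(j,\rho)$, and the lattice $\Lambda^{\otimes2e}$ is Zariski dense. Hence some lattice point avoids all these subsets.
\end{proof}

\section{Cobordism distance and chiral smoothings}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\lambda$ from Lemma~\ref{lem:generic} and let $K=K_\lambda$. It has genus at most $m$, and it lies in $\calf_h$ by Lemma~\ref{lem:solvable}.

Suppose that $Z$ is a cobordism from $M(jK)$ to $M(J)$ with $\beta_1(Z)=0$ and $\beta_2(Z)\le jm/4$. Cap off $M(J)$ with the manifold of Lemma~\ref{lem:cover}(2). Since $M(J)$ is a rational homology sphere, the result satisfies the hypotheses of Theorem~\ref{thm:obstruction}. The subspace $U$ given by that theorem has dimension at least $Cr$. By Lemma~\ref{lem:rank}, there is a $u\in U^r$ with $\rank\Phi_{u,\bar u}\ge\binom r{2e}$. Theorem~\ref{thm:obstruction} says that $\Phi_{u,\bar u}(\lambda)\in\calz$, contrary to the choice of $\lambda$.

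The bound on $d(jK,J)$ follows by taking $Z=W(F)$ and using Lemma~\ref{lem:cover}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $N=2$. A connected surface $F\subset B^4$ bounded by $K$ can be punctured to give a cobordism to the unknot with $-\chi=\beta_1(F)$. Hence $\beta_1(F)>m/4$.

Suppose that $q$ smoothings convert $K$ into its mirror image, with either string orientation. By Lemma~\ref{lem:cover}(1), there is a cobordism from $M(K)$ to $-M(K)$ with $\beta_1=0$ and $\beta_2=q$. Remove a neighborhood of an arc joining its two ends, and also an open ball. This leaves a cobordism from $M(K\cs K)$ to $S^3$ with the same $\beta_1$ and $\beta_2$. So $q>m/2$.

For the last statement, let $N$ be arbitrary. The manifold $M(jK)$ is not rationally homology cobordant to any $M(J)$ with $J\in\calf_{h+1/2}$, for $1\le j\le N$. Thus $\mathcal G_h/\mathcal G_{h+1/2}$ has more than $N$ elements.
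\end{proof}

The method has two limitations. First, the knots come from a dimension count and are not given explicitly. Second, $K$ depends on $N$, so the argument does not show that a single knot in $\calf_h$ has multiples of unbounded nonorientable genus. We do not know whether the knots constructed here have that property.

\end{document}
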